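# A necessary and sufficient condition for the $L^p$-continuity of wave operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V\in L^q(\mathbb R^n)$, $q>n/2$, $n\ge4$, be real and compactly supported, with zero energy regular for $-\Delta+V$. Write $V=\Delta\phi+|\nabla\phi|^2$ modulo a smooth function. We prove that the wave operators are bounded on $L^p$ for all $1<p<\infty$ if and only if the Radon transform of $\phi$ has $n-\epsilon$ derivatives in $L^1$ for every $\epsilon>0$. In high dimensions no linear condition on $V$ can replace this one. For $(-\Delta)^\alpha+V$ with $\alpha>1$ and $2\alpha<n\le8\alpha-4$ we obtain a linear necessary and sufficient condition.

## 1. Introduction

Let $H_0=(-\Delta)^\alpha$ and $H=H_0+V$ on $\mathbb R^n$, where $\alpha\ge1$, $n>2\alpha$ and $V$ is real. The wave operators and the scattering operator are
$$W_\pm=s\text{-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad S=W_+^*W_-.$$
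Since $f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*$, bounds for $W_\pm$ on $L^p$ carry estimates for $H_0$ over to $H$.

When $n>4\alpha-1$ such bounds can fail for continuous, compactly supported potentials [7]. We ask for which potentials they hold. The obstruction is local regularity, so we take $V$ compactly supported throughout.

Let $\mathbf Rf(\omega,t)=\int_{x\cdot\omega=t}f$ be the Radon transform. Denote by $\mathcal X^s$ the set of compactly supported $f\in L^1$ such that
$$\int_{S^{n-1}}\big\|\langle D_t\rangle^{\sigma}\mathbf Rf(\omega,\cdot)\big\|_{L^1(\mathbb R)}\,d\omega<\infty\quad\text{for all }\sigma<s.$$
By Plancherel's theorem, compactly supported elements of $H^s$, $s\geq 0$, belong to $\mathcal X^{s+\frac{n-1}2}$.

Let $V\in L^q$ with $n/2<q<\infty$. A *Riccati function* for $V$ is a real, compactly supported $\phi\in W^{2,q}$ such that
$$V=\Delta\phi+|\nabla\phi|^2+U,\qquad U\in C_c^\infty.\tag{1.1}$$
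One always exists. Take the positive Dirichlet ground state $\psi$ of $-\Delta+V$ on a large ball, and multiply $\log\psi$ by a cut-off equal to one near $\operatorname{supp}V$.

For $\alpha=1$, zero energy is *regular* if $Hu=0$ has no nonzero continuous solution vanishing at infinity.

**Theorem 1.1.** *Let $\alpha=1$ and $n\ge4$. Let $V\in L^q$, $q>n/2$, be real and compactly supported, with zero energy regular, and let $\phi$ be any Riccati function for $V$. The following are equivalent.*

i) *$W_\pm$ are bounded on $L^p$ for all $1<p<\infty$.*

ii) *$W_\pm$ are bounded on $L^{p_j}$ for a sequence $p_j\to1$, or for a sequence $p_j\to\infty$.*

iii) *$S$ is bounded on $L^p$ for all $1<p<\infty$.*

iv) *$\phi\in\mathcal X^n$.*

*If $\phi\in\mathcal X^s$ for some $s>n$, then $W_\pm$ are also bounded on $L^1$ and $L^\infty$. Each of* ii) *and* iii) *implies* iv) *with no assumption at zero energy.*

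**Corollary 1.2.** *Assume the hypotheses of Theorem 1.1.*

a) *Let $V=v(|x|)$ be bounded, and smooth near the origin. Then* i) *holds if and only if $v\in W^{\sigma,1}_{\rm loc}(0,\infty)$ for all $\sigma<\frac{n-3}2$. For the square well $g\mathbf 1_{|x|<1}$, $g\ne0$, it holds if and only if $n\le5$.*

b) *If $n=4,5$ and $V$ is bounded, then* i) *holds if and only if $V\in\mathcal X^{n-2}$.*

c) *If $V\in H^{\frac{n-3}2}$, then* i) *holds. If $V\in H^s$ with $s>\frac{n-3}2$, then $W_\pm$ are bounded for all $1\le p\le\infty$, and hence $\|e^{-itH}P_{ac}(H)\|_{1\to\infty}\lesssim|t|^{-n/2}$.*

In general the quadratic term in (1.1) cannot be dropped.

**Theorem 1.3.** *Let $\alpha=1$ and $n\ge14$. There is a real $V\in C_c(\mathbb R^n)$ for which* i) *holds, while* ii) *fails for the potentials $g_jV$ along a sequence $g_j\downarrow0$.*

For larger $\alpha$, integer or not, the criterion is linear in a wider range of dimensions.

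**Theorem 1.4.** *Let $\alpha>1$ and $2\alpha<n\le8\alpha-4$. Let $V$ be real, bounded and compactly supported. Suppose that $H$ has no positive eigenvalues and that zero energy is regular in the sense of* [6]. *Then $W_\pm$ are bounded on $L^p$ for all $1<p<\infty$ if and only if $V\in\mathcal X^{n-2\alpha}$.*

We do not characterize boundedness for a single $p$. The endpoints $p=1,\infty$ at borderline regularity remain open, as does the case $\alpha>1$, $n>8\alpha-4$.

The $L^p$ theory is due to Yajima [17]. His smoothness hypothesis, $\mathcal F(\langle x\rangle^\sigma V)\in L^{\frac{n-1}{n-2}}$, corresponds to more than $\frac n{n-1}\cdot\frac{n-3}2$ derivatives in $L^2$. Erdoğan and Green [9] treated integer $\alpha$. Erdoğan, Goldberg and Green [6] treated all $\alpha>1$, and their paper is our starting point. Beceanu and Schlag [4] gave structure formulas for $n=3$.

In the other direction, Goldberg and Visan [12] and Erdoğan, Goldberg and Green [7] showed that $C^s$, $s<\frac{n-3}2$, contains potentials for which the dispersive estimate and the wave operator bounds fail. Their arguments use the uniform boundedness principle and do not decide the question for a given $V$. That exponent is sharp for the dispersive estimate when $n=5,7$ [8], and it is suggested in [7] that Yajima's exponent is not optimal. The recent threshold classification of Cheng, Miao and Yao [5] concerns low energies and relies on Yajima's hypothesis for the rest. We know of no earlier necessary and sufficient regularity condition.

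The proof has two parts.

For sufficiency, conjugation by $e^\phi$ turns $V$ into the drift $-2\nabla\phi\cdot\nabla$. In the pseudoconformal time $s=1/4t$, each Fourier mode of this drift is bounded on $L^\infty$ by the Radon norm of $\phi$. The zero mode gives Yajima's formula for the first Born term, and the other modes control all higher terms.

For necessity, we recover $\phi$ from the scattering amplitude by a Born approximation, an idea from inverse scattering [2, 16]. The nonlinear terms are removed by a bootstrap through interpolation norms, based on the Schatten bounds of Frank and Sabin [10]. One-dimensional precedents for an equivalence between scattering data and a Riccati variable are Baxter's theorem [3] and the theory of Miura potentials [11].

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $\|K\|_{\rm adm}=\|K\|_{1\to1}+\|K\|_{\infty\to\infty}$. The parameters $\Lambda,L,\mu,\nu$ are dyadic. An estimate containing $\Lambda^\epsilon$ is asserted for every $\epsilon>0$. Fix $0\le\beta\in C_c^\infty(\frac12,2)$ with $\sum_\Lambda\beta(\lambda/\Lambda)=1$ for $\lambda>0$, and put $P_\Lambda=\beta(|D|/\Lambda)$.

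Except in Section 7 we take $\alpha=1$. Let
$$G(\lambda)=(-\Delta-\lambda^2-i0)^{-1},\qquad \mathcal E_\lambda g(x)=\int_{S^{n-1}}e^{i\lambda x\cdot\omega}g(\omega)\,d\omega,$$
and let $\Pi(\lambda)=(2\pi)^{-n}\lambda^{n-1}\mathcal E_\lambda\mathcal E_\lambda^*$ be the spectral density of $|D|$. Complex conjugation exchanges $W_+$ and $W_-$, so we work with $W=W_-$. The stationary representation [1] reads
$$(W-1)P_\Lambda=-K_\Lambda[T],\qquad K_\Lambda[\Gamma]:=\int\beta(\lambda/\Lambda)\,G(\lambda)\Gamma(\lambda)\Pi(\lambda)\,d\lambda,\tag{1.2}$$
where $T=V(1+GV)^{-1}$. The same formula with $G-G^*$ as the leftmost factor gives $(S-1)P_\Lambda$.

Section 2 collects kernel estimates, and Section 3 bounds the Born series. Sections 4 and 5 prove the sufficiency of iv), including the endpoint statement, and Section 6 proves its necessity. Since i) clearly implies ii) and iii), this gives Theorem 1.1. The remaining results are proved in Sections 7 and 8.

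## 2. Preliminary Estimates

Lowering $q$, we assume $\frac n2<q\le\frac{n+1}2$. In particular $q>2$. Set $\delta=2-n/q\in(0,1)$ and $\kappa=\delta/3$. Fix a real $\chi\in C_c^\infty$ equal to one near the supports of $V,\phi,U$. Let $\mathbb B$ be a ball about the origin containing the unit neighborhood of $\operatorname{supp}\chi$.

Define
$$[f]_\mu=\mu^n\|\mathbf RP_\mu f\|_{L^1(S^{n-1}\times\mathbb R)},\qquad \|f\|_*=\|f\|_1+\sum_{\mu\ge1}[f]_\mu,$$
$$\mathcal L_jf(\rho,\omega)=\int_0^\infty\sigma^j\hat f(\sigma\omega)e^{i\sigma\rho}\,d\sigma .$$
The Fourier transform of $\mathbf Rf$ in $t$ is $\hat f(\sigma\omega)$. Hence $[f]_\mu\lesssim\mu^n\|f\|_1$, and a compactly supported $f$ lies in $\mathcal X^s$ exactly when $[f]_\mu\lesssim\mu^{n-s+\epsilon}$ for $\mu\geq1$. Similarly,
$$\|\mathcal L_jf\|_{L^1}\lesssim\|f\|_1+\sum_{\mu\ge1}\mu^{j-n}[f]_\mu\qquad(j>0).\tag{2.1}$$

**Lemma 2.1.** *Let $\Lambda\ge1$. If $g\in L^1(\mathbb R)$ has spectrum in $[-2\Lambda,2\Lambda]$ and $|e|=1$, then $\|\chi(x)g(x\cdot e)\|_*\lesssim\Lambda\|g\|_1$. Moreover, $\|\chi P_\Lambda f\|_*\lesssim[f]_\Lambda$ and $\|f\|_\infty\lesssim\|f\|_*$.*

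*Proof.* Take $e=e_1$ and let $\chi_b=\chi(b,\cdot)$. The Fourier transform of $\chi g$ at $\sigma\omega$ is
$$\int g(b)e^{-ib\sigma\omega_1}\hat\chi_b(\sigma\omega')\,db.$$
The inverse transform of $\sigma\mapsto\beta(|\sigma|/\mu)\hat\chi_b(\sigma\omega')$ has $L^1$ norm $O(\langle\mu\omega'\rangle^{-n})$. Integrating in $\omega$ gives $[\chi g]_\mu\lesssim\mu\|g\|_1$. For $\mu\gg\Lambda$ only frequencies $\gtrsim\mu$ of $\chi$ contribute, so $[\chi g]_\mu\lesssim\mu^{-1}\|g\|_\infty\lesssim\mu^{-1}\Lambda\|g\|_1$. Summing in $\mu$ proves the first claim.

Fourier inversion in polar coordinates gives $P_\Lambda f=\int g_\omega(x\cdot\omega)\,d\omega$, with $g_\omega$ as above and $\Lambda\int\|g_\omega\|_1d\omega\lesssim[f]_\Lambda$. The other two claims follow. ∎

With $r=|x-y|$, the kernels of $G$ and $\Pi$ are $e^{i\lambda r}r^{2-n}F(\lambda r)$ and $\lambda^{n-1}\sum_\pm e^{\pm i\lambda r}F_\pm(\lambda r)$, where
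$$|\partial_\lambda^jF(\lambda r)|\lesssim\lambda^{-j}\langle\lambda r\rangle^{\frac{n-3}2},\qquad|\partial_\lambda^jF_\pm(\lambda r)|\lesssim\lambda^{-j}\langle\lambda r\rangle^{-\frac{n-1}2}.\tag{2.2}$$

Let $\mathcal C$ be the Hölder space $C^{2\kappa}(2\overline{\mathbb B})$. Let $\mathcal D$ consist of the elements of $W^{-\kappa,q}$ supported in $\overline{\mathbb B}$. Multiplication is bounded from $\mathcal C\times\mathcal D$ to $\mathcal D$. The kernel of $\partial_\lambda^jG$ lies locally in $B^\delta_{q',\infty}$, so
$$\|\partial_\lambda^jG(\lambda)\|_{\mathcal D\to\mathcal C}\lesssim\lambda^{-j}\langle\lambda\rangle^{C_j}.\tag{2.3}$$
For a family $\Gamma(\lambda):\mathcal C\to\mathcal D$ put
$$\|\Gamma\|_\Lambda=\max_{j\le n+1}\ \sup_{\Lambda/2\le\lambda\le2\Lambda}\min(1,\Lambda)^j\|\partial_\lambda^j\Gamma(\lambda)\|_{\mathcal C\to\mathcal D}.$$
Its amplitude and scattering kernel are
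$$\mathcal A(\lambda,\theta,\omega)=\int e^{-i\lambda\theta\cdot z}\,\Gamma(\lambda)[e^{i\lambda\omega\cdot(\cdot)}](z)\,dz,$$
$$k_\Lambda[\Gamma](\rho,\theta,\omega)=\int\beta(\lambda/\Lambda)\lambda^{n-2}e^{i\lambda\rho}\mathcal A(\lambda,\theta,\omega)\,d\lambda.$$

**Lemma 2.2.** *Let $\|\Gamma\|_\Lambda\le1$, $K=K_\Lambda[\Gamma]$ and $k=k_\Lambda[\Gamma]$.*

a) *If $\Lambda\le1$, then $\int|K(x,y)|\,dx\lesssim\Lambda^{n-2}$ and $\int|K(x,y)|\,dy\lesssim(\langle\Lambda x\rangle/\langle x\rangle)^{n-2}$.*

b) *There are $C_0,c>0$ such that, for $\Lambda,R\ge1$, we have $\|K\|_{\rm adm}+\|k\|_{L^1}\lesssim\Lambda^{C_0}$ and*
$$\begin{aligned}\int|K(R\theta,y)|\,dy&=c\iint|k|\,d\rho\,d\omega+O(\Lambda^{C_0}/R),\\ \int|K(x,R\omega)|\,dx&=c\iint|k|\,d\rho\,d\theta+O(\Lambda^{C_0}/R).\end{aligned}\tag{2.4}$$
*If $|x|\le R$, then $\int_{|y|>2R}|K|\,dy\lesssim\Lambda^{C_0}/R$, and likewise with $x$ and $y$ exchanged.*

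*Proof.* Extract the phases $e^{i\lambda(|x|\pm|y|)}$ and integrate by parts in $\lambda$. Use (2.3) for $x\in2\mathbb B$ and (2.2) elsewhere. For $\Lambda\le1$ this gives
$$|K(x,y)|\lesssim\Lambda^n\langle x\rangle^{2-n}\langle\Lambda x\rangle^{\frac{n-3}2}\langle\Lambda y\rangle^{-\frac{n-1}2}\langle\Lambda(|x|-|y|)\rangle^{-n-1},$$
and a) follows in polar coordinates.

For $\Lambda\ge1$ it gives
$$|K(x,y)|\lesssim\Lambda^C(\langle x\rangle\langle y\rangle)^{-\frac{n-1}2}\langle|x|-|y|\rangle^{-n-1},\qquad|k|\lesssim\Lambda^C\langle\rho\rangle^{-n-1}.$$
This proves all of b) except (2.4). For $z\in2\mathbb B$ and large $r,s$, the Hankel asymptotics are
$$G(\lambda)(r\theta,z)=r^{-\frac{n-1}2}e^{i\lambda r}\big(c_0\lambda^{\frac{n-3}2}e^{-i\lambda\theta\cdot z}+O(\Lambda^C/r)\big),$$
$$\Pi(\lambda)(z,s\omega)=s^{-\frac{n-1}2}\sum_\pm e^{\pm i\lambda s}\big(c_\pm\lambda^{\frac{n-1}2}e^{\mp i\lambda\omega\cdot z}+O(\Lambda^C/s)\big).$$
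The constants are nonzero, and the errors may be differentiated in $\lambda$ and $z$. Integrate by parts $n+1$ times in every term except the leading one with phase $e^{i\lambda(r-s)}$. Since $r+s\lesssim\min(r,s)\langle r-s\rangle$, we get
$$K(r\theta,s\omega)=(rs)^{-\frac{n-1}2}\Big(c_0c_-\,k(r-s,\theta,\omega)+O\Big(\frac{\Lambda^C}{(r+s)\langle r-s\rangle^{n}}\Big)\Big).\tag{2.5}$$
By the preceding bounds, (2.5) holds for all $r,s\ge1$. Now (2.4) follows from $(s/r)^{\frac{n-1}2}=1+O(r^{-1}\langle r-s\rangle^{\frac{n-1}2})$. ∎

Let $\mathbf 1_R$ be the indicator of $\{|x|\le2R\}$. The main terms in (2.4) do not depend on $R$. Therefore, for any $\Gamma$ and $\Lambda,R\geq1$,
$$\|K_\Lambda[\Gamma]\|_{\rm adm}+\|k_\Lambda[\Gamma]\|_{L^1}\lesssim\|\mathbf 1_RK_\Lambda[\Gamma]\mathbf 1_R\|_{\rm adm}+R^{-1}\Lambda^{C_0}\|\Gamma\|_\Lambda.\tag{2.6}$$

Finally, we need the following Schatten class bounds of Frank and Sabin [10, Theorems 2 and 12], which refine [15]:
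$$\begin{aligned}\|v\mathcal E_\lambda\|_{\mathfrak S^{4q}}&\lesssim\lambda^{-\frac n2+\frac n{2q}}\|v\|_{2q},\\ \|v_1G(\lambda)v_2\|_{\mathfrak S^{2q}}&\lesssim\lambda^{-\delta}\|v_1\|_{2q}\|v_2\|_{2q}.\end{aligned}\tag{2.7}$$
They are proved there for $v\mathcal E_1\mathcal E_1^*\bar v$ and $v_1Gv_2$ with the exponent $\frac{(n-1)q}{n-q}$, which is at most $2q$.

## 3. Born Series

We expand in powers of the Riccati function. Let $Y$ be the real vector space of pairs $w=(f,c)$, where $c\in\mathbb R$ and $f\in W^{2,q}$ is real and supported in $\operatorname{supp}\chi$. Put
$$\|w\|_Y=\|f\|_{W^{2,q}}+|c|,\qquad\|w\|_*=\|f\|_*+|c|,$$
and identify $f$ with $(f,0)$. Define $T_J(w)$ by
$$V_z=z(\Delta f+cU)+z^2|\nabla f|^2,\qquad V_z(1+GV_z)^{-1}=\sum_{J\ge1}z^JT_J(w).$$
Then $T_J$ is a homogeneous polynomial of degree $J$ in $w$. It is a sum of at most $2^J$ products $\pm V_1GV_2\cdots GV_j$, where $J/2\le j\le J$ and each $V_i$ is $\Delta f+cU$ or $|\nabla f|^2$.

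Since $W^{1-\kappa,q}\subset L^{2q}$, (2.3) gives, for $\Lambda\ge1$, $w'=(f',c)$ and $C=C(J)$,
$$\begin{aligned}\|T_J(w)\|_\Lambda&\lesssim\Lambda^C\|w\|_Y^J,\\ \|T_J(w)-T_J(w')\|_\Lambda&\lesssim\Lambda^C(\|w\|_Y+\|w'\|_Y)^{J-1}\|f-f'\|_{W^{2-\kappa,q}}.\end{aligned}\tag{3.1}$$

The goal of this section is the following bound.

**Proposition 3.1.** *For $J\ge1$ and $\Lambda\ge2$,*
$$\|K_\Lambda[T_J(w)]\|_{\rm adm}+\|k_\Lambda[T_J(w)]\|_{L^1}\lesssim_J(\log\Lambda)^{2J}\big(\|w\|_*+\Lambda^{-1}\|w\|_Y\big)^J.$$

For a differential operator $B$ and $b\in C_c^\infty(0,\infty)$, set
$$B(t)=e^{-itH_0}Be^{itH_0},\qquad M_b(B)=\int_0^\infty b(1/4t)B(t)\,dt.$$

**Lemma 3.2.** *Let $f\in C_c^\infty(\mathbb B)$ and $\Lambda\geq1$. For some $l=l(n)$,*
$$\|M_b(-2\nabla f\cdot\nabla)\|_{\infty\to\infty}\lesssim\|\hat b\|_1\|f\|_*,\tag{3.2}$$
$$\|M_b(f)\|_{\rm adm}+\Lambda^{1/2}\|M_b(f)P_\Lambda\|_{\rm adm}\lesssim\|\hat b\|_1\|f\|_{C^l}.\tag{3.3}$$

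*Proof.* By the formula for the free propagator and the substitution $s=1/4t$, the kernel of $M_b(f)$ is
$$\frac1{4\pi^n}\int_0^\infty b(s)s^{n-2}e^{is(|x|^2-|y|^2)}\hat f(2s(x-y))\,ds.$$
For $x\ne y$ we may insert the Fourier inversion formula for $b$. It then suffices to bound the kernels obtained for $b(s)=e^{ius}$, uniformly in $u\in\mathbb R$.

Write $x-y=r\omega$ and $\sigma=2sr$. The kernel becomes
$$c_nr^{1-n}\mathcal L_{n-2}f(\rho,\omega),\qquad\rho=\frac{|x|^2-|y|^2+u}{2r}=x\cdot\omega-\frac r2+\frac u{2r}.\tag{3.4}$$

We have $-2\nabla f\cdot\nabla=\Delta f+[H_0,f]$ and $[H_0,f](t)=i\frac d{dt}f(t)$. Integration by parts gives $M_b([H_0,f])=M_{4is^2b'}(f)$. Passing from $f$ to $-2\nabla f\cdot\nabla$ therefore multiplies the integrand by
$$-4s^2(r^2+u)=-\sigma^2(1+u/r^2)=2\sigma^2\,\partial_r\rho,$$
where the derivative is taken with $x$ and $\omega$ fixed. The new kernel is
$$2c_nr^{1-n}(\partial_r\rho)\,\mathcal L_nf(\rho,\omega).$$
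The map $r\mapsto\rho$ has at most two intervals of monotonicity. Changing variables from $r$ to $\rho$, we see that the $L^1(dy)$ norm of this kernel is $O(\|\mathcal L_nf\|_{L^1})$. With (2.1) this proves (3.2).

For (3.3), normalize $\|f\|_{C^l}=1$. Then $\mathcal L_{n-2}f$ and its first derivatives are $O(\langle\rho\rangle^{-3})$. Put $\mathfrak m=r^{1-n}\langle\rho\rangle^{-2}$ and $d=\langle(x,y)\rangle$. The kernel (3.4) is $O(\mathfrak m)$, and its gradient is $O(\mathfrak m\,d/r)$. As $\omega$ ranges over the sphere, $x\cdot\omega$ has density $O(1/|x|)$. Hence
$$\int\mathfrak m\,dy\lesssim\int_0^\infty\Big\langle\frac{r-u/r}{\langle x\rangle}\Big\rangle^{-2}\frac{dr}{\langle x\rangle}\lesssim1.$$
The last step uses $r-u/r\ge r$ if $u\le0$, and $\partial_r(r-u/r)\ge1$ if $u>0$. For small $\eta$, the region $r\lesssim\eta d$ contributes $O(\eta)$. The same statements hold for $\int\mathfrak m\,dx$. This bounds the first term in (3.3).

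For the second term, split the kernel smoothly at $r=\eta d$. In the outer part, write $P_\Lambda$ as $\Lambda^{-1}$ times the divergence of a convolution with a uniformly integrable kernel, and integrate by parts. The resulting bound is $\eta+(\eta\Lambda)^{-1}$. Take $\eta\approx\Lambda^{-1/2}$. ∎

**Lemma 3.3.** *Fix $j$ and $N$, and let $l=l(n,j)$ be large. Let $B_1,\dots,B_j$ be operators of order at most one, with coefficients in $C_c^\infty(\mathbb B)$ of $C^l$ norm $O(\Lambda^N)$. For $\Lambda\ge2$,*
$$\int\beta(\lambda/\Lambda)GB_1\cdots GB_j\Pi\,d\lambda=\int_{\mathbb R^j}a(u)M_{b_{u_1}}(B_1)\cdots M_{b_{u_j}}(B_j)P_\Lambda\,du+E,$$
*where $\|a\|_1\lesssim(\log\Lambda)^j$, $\|\hat b_u\|_1\lesssim\log\Lambda$ and $\|E\|_{1\to\infty}\lesssim\Lambda^{-N}$.*

*Proof.* Use $G(\lambda)=i\int_0^\infty e^{-i\tau(H_0-\lambda^2)}d\tau$ and put $t_h=\tau_1+\dots+\tau_h$. The left side equals
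$$i^j\int_{0<t_1<\dots<t_j}B_1(t_1)\cdots B_j(t_j)P_\Lambda\,dt.$$
The integrand is $e^{-i\tau_1H_0}B_1\cdots e^{-i\tau_jH_0}B_je^{it_jH_0}P_\Lambda$. For $g$ supported in $\mathbb B$ and any $l'$,
$$\|e^{-i\tau H_0}g\|_{C^{l'}}\lesssim\langle\tau\rangle^{-n/2}\|g\|_{C^{l'+n}},\qquad\|e^{itH_0}P_\Lambda\|_{L^1\to C^{l'}}\lesssim\Lambda^{n+l'}.$$
So the integrand has $L^1\to L^\infty$ norm $O(\Lambda^C\prod\langle\tau_h\rangle^{-2})$. The region where some $\tau_h\notin[\eta,1/\eta]$ contributes $O(\Lambda^C\eta)$. Choose $\eta$ to be a large negative power of $\Lambda$, so that this is $O(\Lambda^{-N})$.

Let $\zeta$ be a sum of $O(\log\Lambda)$ consecutive dyadic dilates of $\beta$, equal to one on $[\eta^4,1/\eta]$. With $s_h=1/4t_h$ and $s_{j+1}=0$, put
$$Z(s)=\prod_{h=1}^j\zeta(s_h-s_{h+1}).$$
This function takes values in $[0,1]$ and is supported in the ordered region. It equals one when all $\tau_h\in[\eta,1/\eta]$. Up to the allowed error, we may replace the indicator of the ordered region by $Z$.

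By a linear change of variables, $Z(s)=\int a(u)e^{iu\cdot s}du$ with $\|a\|_1\lesssim\|\hat\zeta\|_1^j\lesssim(\log\Lambda)^j$. Let $\zeta_1$ be a similar dyadic sum, equal to one on every coordinate projection of $\operatorname{supp}Z$. The lemma follows with $b_u(s)=\zeta_1(s)e^{ius}$. ∎

*Proof of Proposition 3.1.* Normalize so that $\|w\|_*\le1$ and $\|w\|_Y\le\Lambda$. Mollify $f$ with a smooth probability density, at a scale that is a large negative power of $\Lambda$. This does not increase $\|f\|_*$. By (3.1) and Lemma 2.2, it changes the left side by $O(1)$. We may thus assume that $f\in C_c^\infty(\mathbb B)$, with each $C^l$ norm polynomial in $\Lambda$. By (2.6), it suffices to bound $\mathbf 1_RK_\Lambda[T_J]\mathbf 1_R$ with $R$ a fixed power of $\Lambda$.

Let $B=-2\nabla f\cdot\nabla+cU$. Direct computation gives
$$e^{-zf}(H_0+V_z)e^{zf}=H_0+zB,\qquad e^{zf}(H_0+V_z)e^{-zf}=H_0+zB^*.\tag{3.5}$$
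Suppose $H_0u_0=\lambda^2u_0$, and let $u=(1+GV_z)^{-1}u_0$ for small $z$. Put $\tilde u=e^{-zf}u$. Since $\tilde u-u$ has compact support,
$$\tilde u-u=G(H_0-\lambda^2)(\tilde u-u)=-zGB\tilde u+GV_zu.$$
Thus $\tilde u=u_0-zGB\tilde u$. Comparing powers of $z$ in $u=e^{zf}\tilde u$ yields
$$-K_\Lambda[T_J]=\sum_{j=0}^J\frac{f^{J-j}}{(J-j)!}\int\beta(\lambda/\Lambda)(-GB)^j\Pi\,d\lambda.$$
Apply Lemma 3.3, with $N$ so large that $R^n\Lambda^{-N}\le1$, and then Lemma 3.2. Since $\|f\|_\infty\lesssim1$, we obtain
$$\|\mathbf 1_RK_\Lambda[T_J]\mathbf 1_R\|_{\infty\to\infty}\lesssim(\log\Lambda)^{2J}.$$
The second identity in (3.5) gives the same expansion with $-f$ and $B^*$ in place of $f$ and $B$. As $M_b(B^*)=M_{\bar b}(B)^*$, this proves the bound on $L^1$. ∎

## 4. Low Energies

**Proposition 4.1.** *If zero energy is regular, then $WP_{\le\Lambda_0}$ is bounded on $L^p$ for every $\Lambda_0$ and $1\le p\le\infty$.*

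*Proof.* The operator $G(\lambda)V$ is compact on $C(\overline{\mathbb B})$ and continuous in $\lambda\ge0$. The operator $1+G(\lambda)V$ is injective. At $\lambda=0$ this is the hypothesis, and for $\lambda>0$ it follows from Rellich's theorem and unique continuation [13]. Differentiating the inverse gives $\|T\|_\Lambda\lesssim1$ for $\Lambda\le\Lambda_0$. Lemma 2.2 now gives the bound on $L^1$.

For $L^\infty$, fix $x$. The bounds of Lemma 2.2 are summable over $\langle x\rangle^{-1}\le\Lambda\le\Lambda_0$. For smaller $\Lambda$ we subtract the zero energy term, as in [6, 9].

Let $\ell(\lambda)$ be the functional $u\mapsto[G(\lambda)T(\lambda)u](x)$ on $C(\overline{\mathbb B})$. For $\lambda r\lesssim1$, the kernel of $\partial_\lambda^j(G(\lambda)-G(0))$ is $O(\lambda^{1-j}r^{3-n})$. Consequently
$$\|\partial_\lambda^j(\ell(\lambda)-\ell(0))\|\lesssim\lambda^{1-j}\qquad\text{when }\lambda\langle x\rangle\lesssim1.$$
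Integration by parts shows that $\ell(\lambda)-\ell(0)$ contributes $O(\Lambda^{n+1}\langle\Lambda y\rangle^{-n-1})$ to $K_\Lambda[T](x,y)$. This is summable over $\Lambda$ in $L^1(dy)$. The contributions of $\ell(0)$ add up to $\ell(0)P_{<1/\langle x\rangle}f=O(\|f\|_\infty)$. ∎

## 5. High Energy

Put $w_\infty=(\phi,1)$ and $w_L=(\chi P_{\le L}\phi,1)$. These are uniformly bounded in $Y$.

**Lemma 5.1.** *Given $N$, there are integers $J_0,N'$ such that, for large $\Lambda$ and $L=\Lambda^{N'}$,*
$$\Big\|T-\sum_{J\le J_0}T_J(w_\infty)\Big\|_\Lambda+\sum_{J\le J_0}\|T_J(w_\infty)-T_J(w_L)\|_\Lambda\lesssim\Lambda^{-N}.$$
*Moreover, $\|K_\Lambda[T]\|_{2\to2}\lesssim\Lambda^{-\delta/2}$.*

*Proof.* By (2.7), $GV_i$ has norm $O(\lambda^{-\delta})$ on $L^{2q'}(\mathbb B)$. By Young's inequality, $GV_i$ and its first $n+1$ derivatives map $L^a(\mathbb B)$ to $L^b(\mathbb B)$ with norm $O(\Lambda^C)$, provided $a\ge2q'$ and $0\le\frac1a-\frac1b<\frac\delta n$.

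In a product $V_1G\cdots GV_j$, at most $n+1$ factors are differentiated. A bounded number of factors on the left take us from $L^{2q'}$ to $L^\infty$. Each remaining factor gains $\Lambda^{-\delta}$. Hence
$$\|V_1G\cdots GV_j\|_\Lambda\le C^j\Lambda^{C-\delta j},$$
with $C$ independent of $j$. For large $\Lambda$ the series $T=\sum_JT_J(w_\infty)$ therefore converges absolutely, and its tail is $O(\Lambda^{-N})$ if $J_0$ is large. The second sum is controlled by (3.1), since $\|\phi-\chi P_{\le L}\phi\|_{W^{2-\kappa,q}}\lesssim L^{-\kappa}$.

Let $v=|V|^{1/2}$. By (2.7), $T=vT'v$ with $T'$ uniformly bounded on $L^2$ for large $\lambda$, and
$$\int_{\Lambda/2}^{2\Lambda}\|v\Pi(\lambda)f\|_2^2\,d\lambda\lesssim\Lambda^{1-\delta}\|f\|_2^2.$$
Since $v\in L^n$, Kato smoothing [14, 15] gives $\int\|vG(\lambda)^*g\|_2^2\,\lambda\,d\lambda\lesssim\|g\|_2^2$. The last claim follows by Cauchy–Schwarz. ∎

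*Proof that* iv) *implies* i). By Lemma 2.1, $\|w_L\|_*\lesssim L^\epsilon$. Apply Lemma 5.1 with $N=C_0+1$, Proposition 3.1 to each $T_J(w_L)$, and Lemma 2.2 to the remainder. This gives $\|K_\Lambda[T]\|_{\rm adm}\lesssim\Lambda^\epsilon$.

Interpolating with the $L^2$ bound, we see that $\|K_\Lambda[T]\|_{p\to p}$ decays like a power of $\Lambda$ for each $1<p<\infty$. Sum over $\Lambda$ and use Proposition 4.1. ∎

*Proof of the endpoint statement.* Now $\|w_\infty-w_\mu\|_*\lesssim\mu^{-\gamma}$ for some $\gamma>0$. Proposition 3.1 and polarization give
$$\|K_\Lambda[T_J(w_\infty)-T_J(w_\mu)]\|_{\rm adm}\lesssim(\log\Lambda)^{2J}(\mu^{-\gamma}+\Lambda^{-1}).$$
The potentials occurring in $T_J(w_\mu)$ have $C^l$ norms $O(\mu^C)$. For $\mu\le\Lambda$, (2.6), Lemma 3.3 and (3.3) therefore give
$$\|K_\Lambda[T_J(w_\mu)]\|_{\rm adm}\lesssim(\log\Lambda)^{2J}\mu^C\Lambda^{-1/2}.$$
Take $\mu$ comparable to a small power of $\Lambda$. By Lemma 5.1, the norms $\|K_\Lambda[T]\|_{\rm adm}$ are summable over large $\Lambda$. Proposition 4.1 completes the proof. ∎

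## 6. Necessity

Only large $\Lambda$ occur in this section, so nothing is assumed at zero energy. We first pass from the operators to the scattering kernel.

**Lemma 6.1.** *Suppose that $\|\Gamma\|_\Lambda$ grows at most polynomially, and that $\sup_\Lambda\|K_\Lambda[\Gamma]\|_{p\to p}<\infty$ along a sequence $p\to1$ or $p\to\infty$. Then $\|k_\Lambda[\Gamma]\|_{L^1}\lesssim\Lambda^\epsilon$. For $\Gamma=T$, the same conclusion follows from* iii).

*Proof.* Let $R$ be a fixed power of $\Lambda$ for which the errors in Lemma 2.2 b) are $O(1)$.

Suppose first that $p\to\infty$. Given $x=R\theta$, choose $|f|\le\mathbf 1_R$ with $Kf(x)=\int_{|y|\le2R}|K(x,y)|\,dy$. Near $x$ we have $|\nabla Kf|\lesssim\Lambda^C$, with $C$ independent of $p$. Hence
$$Kf(x)\lesssim1+\Lambda^{Cn/p}\|Kf\|_p\lesssim(\Lambda^CR)^{n/p},$$
and (2.4) gives the claim.

Suppose next that $p\to1$. Given $y=R\omega$, let $f=a(D/\Lambda)\delta_y$, where $a\in C_c^\infty$ equals one near $[\frac12,2]\omega$ and vanishes near $-[\frac12,2]\omega$. By stationary phase, $\Pi(\lambda)f$ has the expansion used in Lemma 2.2, with only the term $e^{-i\lambda R}$ present. Thus $Kf$ satisfies (2.5) with $s=R$, and
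$$\iint|k|\,d\rho\,d\theta\lesssim1+\|\mathbf 1_RKf\|_1\lesssim1+R^{n/p'}\|f\|_p\lesssim(R\Lambda)^{n/p'}.$$

For $S$, use the same $f$. The additional term containing $G^*$ has phase $e^{-i\lambda(|x|+R)}$, so it is absorbed by the error in (2.5). The last display then applies with $(S-1)P_\Lambda$ in place of $K$. ∎

Next we recover the potential to first order. Let $\|w\|_X=\|w\|_*+\|w\|_Y$.

**Lemma 6.2.** *There are real-linear maps $\Gamma\mapsto Q_\Lambda[\Gamma]\in Y$ with the following properties.*

a) *If $\Gamma$ is multiplication by a real function $g$, then $Q_\Lambda[\Gamma]=\chi P_\Lambda\Delta^{-1}g$.*

b) *$\|Q_\Lambda[\Gamma]\|_*\lesssim\|k_\Lambda[\Gamma]\|_{L^1}$.*

c) *$\|Q_\Lambda[T_J(w)]\|_Y\lesssim\Lambda^{-\delta/2}\|w\|_Y^J$ for $J\ge2$.*

*Proof.* The image of $d\theta\,d\omega$ under $(\theta,\omega)\mapsto\theta-\omega$ has density $h(\xi)=c|\xi|^{-1}(4-|\xi|^2)_+^{\frac{n-3}2}$. The function
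$$h_1(\xi)=(2\pi)^n\int\beta(\lambda)\lambda^{-2}h(\xi/\lambda)\,d\lambda$$
is smooth and positive near $\{\frac12\le|\xi|\le2\}$. Let $\gamma(\xi)=-\beta(|\xi|)/(|\xi|^2h_1(\xi))$, and define
$$\Phi(x)=\Lambda^{-1}\iint k_\Lambda[\Gamma]\big(x\cdot(\theta-\omega),\theta,\omega\big)\,d\theta\,d\omega,\qquad Q_\Lambda[\Gamma]=\operatorname{Re}\,\chi\,\gamma(D/\Lambda)\Phi.$$

If $\Gamma=g$, then $\mathcal A=\hat g(\lambda(\theta-\omega))$ and $\Phi=\Lambda^{-2}h_1(D/\Lambda)g$. This proves a).

For fixed $\theta,\omega$, the integrand in $\Phi$ depends on one coordinate only. It is annihilated by $\gamma(D/\Lambda)$ unless $|\theta-\omega|\ge\frac14$. Lemma 2.1 then gives b).

For c), regard $\mathcal A(\lambda)$ as an operator on $L^2(S^{n-1})$, and put
$$\varrho(x)=\iint\mathcal A(\lambda,\theta,\omega)e^{i\lambda x\cdot(\theta-\omega)}\,d\theta\,d\omega.$$
Clearly $\|\varrho\|_\infty\lesssim\|\mathcal A\|_{2\to2}$. Since $h$ is bounded away from the origin, Plancherel and Cauchy–Schwarz give $\|\gamma(D/\Lambda)\varrho\|_2\lesssim\Lambda^{-n/2}\|\mathcal A\|_{\mathfrak S^2}$. Interpolating these two bounds and integrating in $\lambda$, we find
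$$\|Q_\Lambda[\Gamma]\|_Y\lesssim\Lambda^2\|\gamma(D/\Lambda)\Phi\|_q\lesssim\Lambda^{n-n/q}\sup_{\lambda\approx\Lambda}\|\mathcal A(\lambda)\|_{\mathfrak S^q}.$$
For $\Gamma=V_1G\cdots GV_j$ with $j\ge2$ we have $\mathcal A=\mathcal E_\lambda^*\Gamma\mathcal E_\lambda$. By (2.7) and $\frac1{4q}+\frac1{2q}+\frac1{4q}=\frac1q$,
$$\|\mathcal A\|_{\mathfrak S^q}\lesssim\Lambda^{-n+n/q-\delta}\prod\|V_i\|_q.$$
The only other term is $|\nabla f|^2$, which occurs in $T_2$. Since $\nabla f\in W^{\delta/2,2q}$, we have $\|P_\Lambda|\nabla f|^2\|_q\lesssim\Lambda^{-\delta/2}\|f\|_Y^2$, and a) applies. ∎

*Proof that* ii) *or* iii) *implies* iv). Fix $J_0$ and $L=\Lambda^{N'}$ from Lemma 5.1 with $N=C_0$. Applying $Q_\Lambda$ to the expansion of $T$ gives
$$\chi P_\Lambda\phi=b_\Lambda-\sum_{J=2}^{J_0}Q_\Lambda[T_J(w_L)].\tag{6.1}$$
Here $b_\Lambda=Q_\Lambda[T]-\chi P_\Lambda\Delta^{-1}U-Q_\Lambda[E]$ with $\|E\|_\Lambda\lesssim\Lambda^{-C_0}$. Lemmas 6.1, 6.2 b) and 2.2 give $\|b_\Lambda\|_*\lesssim\Lambda^\epsilon$. The other terms in (6.1) are bounded in $Y$, so $\|b_\Lambda\|_X\lesssim\Lambda^\epsilon$.

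For $2\le J\le J_0$, let $\mathcal Q=\mathcal Q(w^1,\dots,w^J)$ be the symmetric multilinear form of $Q_\Lambda[T_J(\cdot)]$. By Proposition 3.1, (3.1), Lemma 6.2 and polarization,
$$\begin{gathered}\|\mathcal Q\|_X\lesssim\Lambda^\epsilon\prod\|w^i\|_X,\qquad\|\mathcal Q\|_X\lesssim\Lambda^{C_1}\prod\|w^i\|_Y,\\ \|\mathcal Q\|_Y\lesssim\Lambda^{-\delta/2}\prod\|w^i\|_Y.\end{gathered}\tag{6.2}$$

For $0<\vartheta\le1$, define the real interpolation norm
$$\mathcal N_\vartheta(w)=\inf\sum_i\|w^i\|_X^{1-\vartheta}\|w^i\|_Y^\vartheta,$$
where the infimum runs over finite decompositions $w=\sum w^i$. Consider the statement
$$\mathcal N_\vartheta(\chi P_\Lambda\phi)\lesssim\Lambda^\epsilon\quad\text{for all }\Lambda\ge1.\tag{6.3}$$
It holds for $\vartheta=1$, and it implies $\mathcal N_\vartheta(w_L)\lesssim L^\epsilon$.

Assume (6.3) for some $\vartheta$. Define $\vartheta'$ by $C_1(\vartheta-\vartheta')=\vartheta'\delta/2$. Raise the three bounds in (6.2) to the powers $1-\vartheta$, $\vartheta-\vartheta'$ and $\vartheta'$, and multiply. The fixed powers of $\Lambda$ cancel, leaving
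$$\|\mathcal Q\|_X^{1-\vartheta'}\|\mathcal Q\|_Y^{\vartheta'}\lesssim\Lambda^\epsilon\prod\|w^i\|_X^{1-\vartheta}\|w^i\|_Y^\vartheta.$$
By multilinearity,
$$\mathcal N_{\vartheta'}(Q_\Lambda[T_J(w_L)])\lesssim\Lambda^\epsilon\mathcal N_\vartheta(w_L)^J.$$
Since $L$ is a fixed power of $\Lambda$, (6.1) yields (6.3) for $\vartheta'$. The ratio $\vartheta'/\vartheta<1$ does not depend on $\vartheta$. Hence (6.3) holds along a sequence $\vartheta\to0$.

Finally, $[f]_\mu\lesssim\min(\|f\|_X,\mu^n\|f\|_Y)$, and $\|\phi-\chi P_{\le L}\phi\|_1\lesssim L^{-2}$. Taking now $L=\mu^n$, we obtain
$$[\phi]_\mu\lesssim\mu^{n\vartheta}\mathcal N_\vartheta(w_L)+\mu^nL^{-2}\lesssim\mu^{n\vartheta+\epsilon}.$$
As $\vartheta$ is arbitrarily small, $\phi\in\mathcal X^n$. This completes the proof of Theorem 1.1. ∎

## 7. Proof of Theorem 1.4

Put $m=2\alpha$ and $G_m(\lambda)=(|D|^m-\lambda^m-i0)^{-1}$. Define $T$ and $K^m_\Lambda$ as in (1.2), with $G_m$ in place of $G$. We use three facts from [6, Propositions 3.3, 3.4 and Section 4].

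- The kernel of $G_m$ is $e^{i\lambda r}r^{m-n}F(\lambda r)$, with $|\partial_\lambda^jF(\lambda r)|\lesssim\lambda^{-j}\langle\lambda r\rangle^{\frac{n+1}2-m}$ for $j\le\frac{n+1}2+m$.
- The operator $1+G_m(\lambda)V$ is injective on $C(\overline{\mathbb B})$ for all $\lambda\ge0$.
- For $\lambda\gtrsim1$, the operator $T-V=-V(H-\lambda^m-i0)^{-1}V$ and each of its derivatives are $O(\lambda^{1-m})$ on $L^2$.

Repeat the proof of Lemma 2.2 with $\mathcal C=C(\overline{\mathbb B})$ and $\mathcal D=L^\infty(\mathbb B)$, integrating by parts $\lfloor\frac{n+1}2\rfloor+1$ times. It shows that every $K^m_\Lambda[T]$ is bounded on $L^1$ and $L^\infty$, and that $\|K^m_\Lambda[T]\|_{p\to p}\lesssim\Lambda^{(n-m)/p}$ for $\Lambda\le1$. It remains to consider large $\Lambda$.

*Step 1: changing the order.* Let $\tilde P$ be a smooth radial multiplier supported in $|\xi|\approx\Lambda$ and equal to one on $\Lambda/4\le|\xi|\le4\Lambda$. For $m,m'\ge1$ we claim that
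$$\|\tilde PK^m_\Lambda[\Gamma]\|_{p\to p}\approx\Lambda^{m'-m}\|\tilde PK^{m'}_\Lambda[\Gamma]\|_{p\to p},\tag{7.1}$$
$$\|(1-\tilde P)K^m_\Lambda[\Gamma]\|_{p\to p}\lesssim\Lambda^{-m}\Big\|\int\beta(\lambda/\Lambda)\Gamma\Pi\,d\lambda\Big\|_{p\to p}.\tag{7.2}$$

For (7.1), the ratio $(|\xi|^{m'}-\lambda^{m'})/(|\xi|^m-\lambda^m)$ and its reciprocal are smooth where $|\xi|,\lambda\approx\Lambda$. For (7.2), the symbol $(|\xi|^m-\lambda^m)^{-1}$, cut off away from its pole, lies in $\mathcal FL^1_\xi$ together with all its $\lambda$-derivatives [6, Lemmas 2.3 and 2.4].

In both cases, expand the symbol in the exponentials $e^{i(a\cdot\xi+b\lambda)/\Lambda}$. Each acts by a translation on the left and by $e^{ib|D|/\Lambda}\tilde P$ on the right. The latter has norm $O(\langle b\rangle^n)$ on $L^p$, which is integrable against the coefficients. This proves the claim.

*Step 2: reduction to the first Born term.* Suppose that $\Gamma$ and its derivatives are uniformly bounded on $L^2(\mathbb B)$. We claim that
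$$\|\tilde PK^m_\Lambda[\Gamma]\|_{p\to p}\lesssim\Lambda^{e},\qquad e=n\big|\tfrac12-\tfrac1p\big|+1-m.\tag{7.3}$$
By (7.1) it suffices to take $m=1$. Cutting $\Gamma$ off to $\lambda\approx\Lambda$, we have
$$\tilde PK^1_\Lambda[\Gamma]f=i\int_0^\infty e^{-it|D|}\tilde P\,[\Gamma(D_t)u](t)\,dt,\qquad u(t)=\mathbf 1_{\mathbb B}e^{it|D|}P_\Lambda f.$$
The case $p=2$ follows from the local energy estimate $\|u\|_{L^2_{t,x}}\lesssim\|f\|_2$ and its dual.

For $p=1$, take $f=\delta_y$. Unitarity and the usual bounds on the half-wave kernel give
$$\|u(t)\|_2\lesssim\Lambda^{\frac n2}\langle y\rangle^{-\frac{n-1}2}\langle|t|-|y|\rangle^{-N},\qquad\|e^{-it|D|}\tilde P\mathbf 1_{\mathbb B}\|_{2\to1}\lesssim\langle t\rangle^{\frac{n-1}2}.$$
The multiplier $\Gamma(D_t)$ preserves $L^2$ with any polynomial weight in $t-t_0$, uniformly in $t_0$. Using $t_0=\pm|y|$ and Cauchy–Schwarz, we get the bound $\Lambda^{n/2}$. The same argument applies to the adjoint, and interpolation proves (7.3).

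Since $T=V-VG_mT$, (7.2) and (7.3) give
$$\|K^m_\Lambda[T]\|_{p\to p}\lesssim\Lambda^e+\Lambda^{-m}\big(1+\|K^m_\Lambda[T]\|_{p\to p}\big).$$
Hence $\|K^m_\Lambda[T]\|_{p\to p}\lesssim\Lambda^e$. A second application gives $\|K^m_\Lambda[T-V]\|_{p\to p}\lesssim\Lambda^{e+1-m}$. This is summable for $1<p<\infty$, because $n\le4m-4$. Thus only $K^m_\Lambda[V]$ matters.

*Step 3: necessity.* If $W$ is bounded for all $1<p<\infty$, then Steps 1 and 2 give $\|K^2_\Lambda[V]\|_{p\to p}\lesssim\Lambda^{m-2}$. Lemmas 6.1 and 6.2, applied to $\Lambda^{2-m}V$, give
$$\|\chi P_\Lambda\Delta^{-1}V\|_*\lesssim\Lambda^{m-2+\epsilon}.$$
Up to rapidly decreasing errors, only $\Lambda\approx\mu$ contributes to $[\chi\Delta^{-1}V]_\mu$. So $\chi\Delta^{-1}V\in\mathcal X^{n-m+2}$, and therefore $V\in\mathcal X^{n-m}$.

*Step 4: sufficiency.* Let $V\in\mathcal X^{n-m}$. In $\tilde PK^2_\Lambda[V]$ we may replace $V$ by the Schwartz function $f=P_{\le C\Lambda}V$. By Yajima's formula [17], the first Born term for $-\Delta+f$ has kernel a constant multiple of (3.4) with $u=0$. Its norm on $L^1$ and $L^\infty$ is $O(\|\mathcal L_{n-2}f\|_{L^1})$, which is $O(\Lambda^{m-2+\epsilon})$ by (2.1).

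Step 1 now gives $\|K^m_\Lambda[V]\|_{\rm adm}\lesssim\Lambda^\epsilon$. The norm on $L^2$ is $O(\Lambda^{1-m})$. Interpolate and sum over $\Lambda$. ∎

## 8. Proofs of Corollary 1.2 and Theorem 1.3

Since $\mathbf R\Delta=\partial_t^2\mathbf R$, condition iv) is equivalent to $V-|\nabla\phi|^2\in\mathcal X^{n-2}$.

*Proof of Corollary 1.2.* a) We may take $\phi=\varphi(|x|)$ smooth near the origin, with $\varphi'$ bounded. Then
$$\mathbf R\phi(\omega,t)=c\int_{t^2}^\infty\varphi(\sqrt u)(u-t^2)^{\frac{n-3}2}\,du.$$
In the variable $t^2$ this is a fractional integral, an elliptic operator of order $-\frac{n-1}2$. So iv) says that $\varphi\in B^\sigma_{1,1}$ locally on $(0,\infty)$ for all $\sigma<\frac{n+1}2$.

We have $v=\varphi''+\frac{n-1}r\varphi'+(\varphi')^2+U$, and $B^\sigma_{1,1}\cap L^\infty$ is an algebra for $\sigma>0$. By induction on the regularity, iv) is equivalent to the stated condition on $v$. A jump belongs to $W^{\sigma,1}_{\rm loc}$ exactly when $\sigma<1$, which gives the claim for the square well.

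b) We may take $\phi\in W^{2,q}$ for every finite $q$. Then $|\nabla\phi|^2\in H^1$, so $|\nabla\phi|^2\in\mathcal X^{\frac{n+1}2}\subset\mathcal X^{n-2}$ when $n\le5$.

c) We have $\phi\in H^2\cap C^\delta$. If $\phi\in H^t$ with $t\ge2$, the paraproduct decomposition gives $|\nabla\phi|^2\in H^{t-2+\delta}$. Iterating (1.1), we find that $V\in H^s$ implies $\phi\in H^{s+2}$. Hence $\phi\in\mathcal X^{s+\frac{n+3}2}$. ∎

*Proof of Theorem 1.3.* We first construct $\phi\in C_c^2\cap\mathcal X^n$ with $|\nabla\phi|^2\notin\mathcal X^{n-2}$.

Write $x=(x_1,x')$ and $x'=(x_2,y,z,x'')$, with $y,z\in\mathbb R^6$. Fix a nonzero $0\le\eta\in C_c^\infty(\mathbb R)$. For large $\mu$, put
$$a(x')=\big[\cos(\mu|y|^2)+\cos(\mu x_2)\cos(\mu|z|^2)\big]\prod_{i\ge2}\eta(x_i),$$
$$A=\mu^{-4}\eta(\mu x_1)a(x'),\qquad\phi_\mu=A\cos(\mu^2x_1).$$
Then $\|\phi_\mu\|_{C^2}\lesssim1$. By stationary phase, $\|\hat a\|_1\lesssim\mu^3$, and $\hat a$ is negligible for $|\xi'|\gg\mu$.

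Up to a negligible error, $\phi_\mu$ is therefore a superposition, of total mass $O(\mu^{-1})$, of functions
$$f=e^{i\zeta\cdot x}\eta(\mu x_1)\tilde\eta(x'),\qquad\zeta=(\pm\mu^2,\zeta'),\quad|\zeta'|\lesssim\mu,$$
where $\tilde\eta$ is a fixed cut-off. The transform $\hat f$ is negligible outside a box of size $\mu^{1+\epsilon}\times\mu^\epsilon\times\dots\times\mu^\epsilon$ about $\zeta$. So $\mathbf Rf(\omega,\cdot)$ is negligible unless $\omega$ is within $O(\mu^{\epsilon-2})$ of $\pm\zeta/|\zeta|$. For these $\omega$ it is bounded and supported in $|t|\lesssim\mu^{-1}$.

It follows that $[f]_\nu\lesssim\mu^{1+\epsilon}$ for $\nu\approx\mu^2$, and that $[f]_\nu$ is negligible for other $\nu$. Thus $[\phi_\mu]_\nu\lesssim\nu^\epsilon$, uniformly in $\mu$.

Let $\Sigma=\{\xi_2=\mu,\ |\xi|\le C\mu\}$ with $C$ large. Since $|\widehat{P_\nu g}(\sigma\omega)|\le\|\mathbf RP_\nu g(\omega,\cdot)\|_1$, we have
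$$\sum_{\nu\approx\mu}[g]_\nu\gtrsim\mu\int_\Sigma|\hat g|\,dS.$$
Apart from terms oscillating at frequency $2\mu^2$, we have $|\nabla\phi_\mu|^2=\frac12\mu^4A^2+\frac12|\nabla A|^2$. On $\Sigma$, only the cross term in $a^2$ contributes to the transform of $A^2$, up to a negligible error. Stationary phase in $y$ and $z$ gives
$$\int_\Sigma|\mathcal F(\mu^4A^2)|\approx\mu^{-4}\mu^3\mu^3=\mu^2,\qquad\int_\Sigma|\mathcal F(|\nabla A|^2)|\lesssim1.$$
Hence $\sum_{\nu\approx\mu}[\,|\nabla\phi_\mu|^2]_\nu\gtrsim\mu^3$.

Set $\phi=\sum_j2^{-j}\phi_{\mu_j}$, with $\mu_j$ increasing sufficiently fast. Then $\phi\in C_c^2\cap\mathcal X^n$. At frequency $\mu_j$, the other terms do not affect the lower bound. Indeed, the earlier terms form a fixed test function, their product with $\nabla\phi_{\mu_j}$ oscillates at frequency $\mu_j^2$, and the later terms are as small in $C^1$ as we wish. The lower bound $4^{-j}\mu_j^3$ shows that $|\nabla\phi|^2\notin\mathcal X^{n-2}$.

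Let $V=\Delta\phi+|\nabla\phi|^2$, so that $V\notin\mathcal X^{n-2}$. Zero energy is regular, by the maximum principle for $e^{-\phi}He^\phi=-\Delta-2\nabla\phi\cdot\nabla$. Theorem 1.1 gives i) for $V$.

Suppose that ii) holds for $gV$ for all small $g>0$. For complex $g$ near zero, put
$$\phi^g=\chi\log\big[(1+gG(0)V)^{-1}1\big].$$
This is analytic in $g$, and for real $g$ it is a Riccati function for $gV$. The functions
$$u_\nu(g)=\frac{\log^+[\phi^g]_\nu}{\log\nu},\qquad\nu\geq2,$$
are subharmonic and uniformly bounded on a small disc. By Theorem 1.1, they tend to zero on its positive radius.

Harmonic measure in the slit disc and dominated convergence give $\limsup_\nu u_\nu(g)\lesssim|g|^{1/2}$. By Hartogs' lemma, for each $\epsilon>0$ we have $[\phi^g]_\nu\le\nu^\epsilon$ on a small circle about zero, for all large $\nu$. Cauchy's formula then shows that
$$\partial_g\phi^g|_{g=0}=-\chi G(0)V\in\mathcal X^n.$$
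Thus $V\in\mathcal X^{n-2}$, a contradiction. ∎
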